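\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\cube}{\{-1,1\}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Pop}{\mathrm{P}}
\newcommand{\Iso}{\mathcal{I}}

\title{Majority Is Stablest and Sharp Eldan--Gross Inequalities\\ for Graph Properties via Vertex Hypercontractivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

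\begin{document}
\maketitle

\begin{abstract}
We determine how noise stable a property of graphs on $n$ vertices can be, and how small its boundary can be. Majority is asymptotically stablest among graph properties for noise rates $t\gg \ln^{-4}n$, and this fails for $t\ll\ln^{-4}n$. At every rate, the noise sensitivity of a graph property $f$ is at least a constant times $\Var(f)\min\{\sqrt t,\,t\ln^2n\}$. The limit $t\to0$ is the recently proved Friedgut--Kalai conjecture. We also show that $\|\,|\nabla f|\,\|_p^p\gtrsim_p\Var(f)\ln^pn$ for $1<p\le2$, and we find the sharp Eldan--Gross inequality at $p=1$, which has a transition at total influence $n^{1/2-o(1)}$. All results extend to hypergraphs. The proofs use fourth-moment inequalities whose constants are governed by the vertex structure of the Fourier supports rather than by their size.
\end{abstract}

\section{Introduction}

\subsection{Background}

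Let $f:\cube^N\to\cube$ be invariant under a transitive group of permutations of its coordinates. By the Kahn--Kalai--Linial (KKL) theorem \cite{KKL}, its total influence satisfies $\Inf(f)\gtrsim\Var(f)\ln N$. Three families of results refine this bound.

The first is isoperimetric. Following Talagrand \cite{Tal93,Tal97}, Eldan and Gross \cite{EG} proved that every Boolean function satisfies
\begin{equation}\label{eq:EG}
\|\,|\nabla f|\,\|_1\gtrsim\Var(f)\Big[\ln\Big(2+\frac{\mathrm e}{\sum_i\Inf_i(f)^2}\Big)\Big]^{1/2}.
\end{equation}
The second is the noise sensitivity theorem of Benjamini, Kalai and Schramm \cite{BKS,KK}, by which a polynomially small value of $\sum_i\Inf_i(f)^2$ forces decorrelation under noise of rate $\gg1/\ln N$. The third consists of Bourgain's tail theorem \cite{Bou,KKO} and the Majority Is Stablest theorem \cite{MOO}, which compare the noise sensitivity of a low-influence function with that of majority. Eldan, Kindler, Lifshitz and Minzer \cite{EKLM} explain how the three are related. Each of them rests on hypercontractivity, which loses its force beyond Fourier level $\ln N$.

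Han and Li \cite{HL} recently obtained higher powers of the logarithm in \eqref{eq:EG} by replacing $\nabla f$ with a higher-order gradient. This leaves the question of when the first-order boundary itself gains a higher power. The classical test case is that of graph properties. Friedgut and Kalai \cite{FK} conjectured that monotone properties of graphs on $n$ vertices have threshold width $O(\ln^{-2}n)$, which corresponds to the influence bound
\begin{equation}\label{eq:FK}
\Inf(f)\gtrsim\Var(f)\ln^2n .
\end{equation}
Bourgain and Kalai \cite{BK} obtained the exponent $2-\epsilon$. Kelman, Kindler, Lifshitz, Minzer and Safra \cite{KKLMS} proved \eqref{eq:FK} up to a factor $(\ln\ln n)^2$. The conjecture and its hypergraph version were settled in 2026 by OpenAI \cite{OAI1,OAI2}, for every edge probability. For graphs under the uniform measure, their key estimate is
\begin{equation}\label{eq:OAI}
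\sum_{1\le|S|\le c\ln^2n}\widehat f(S)^2\lesssim n^{-1/8}\Inf(f).
\end{equation}

Thus \eqref{eq:FK} is the KKL theorem for graph properties. In this paper we prove the counterparts of the three refinements. They do not follow from \eqref{eq:OAI}, which is vacuous once $\Inf(f)$ exceeds $n^{1/8}$. The properties that decide these questions, such as majority or having large maximum degree, have far larger influence.

\subsection{Notations and settings}

Fix an integer $r\ge2$. The case of graphs is $r=2$. Constants $c,C>0$, and those implicit in $\lesssim$, $\gtrsim$, $\asymp$, depend only on $r$ unless a subscript says otherwise. We assume throughout that $n$ is sufficiently large in terms of $r$, and we write
\[
E:=\binom{[n]}r,\qquad N:=|E|,\qquad \ell:=\ln n,\qquad \alpha:=\frac r{r-1},\qquad \Lambda:=\ell^{\alpha}.
\]
For graphs, $\alpha=2$ and $\Lambda=\ln^2n$.

A point $x\in\cube^E$ is an $r$-uniform hypergraph, in which $e$ is present if $x_e=1$. The cube carries the uniform measure unless stated otherwise. A function on it is \emph{invariant} if it is unchanged by permutations of $[n]$. A \emph{property} is an invariant function with values in $\cube$. Monotonicity is never assumed.

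The derivative $\D_ef$ is half the difference between the values of $f$ at $x_e=1$ and at $x_e=-1$. We set
\[
|\nabla f|^2:=\sum_e(\D_ef)^2,\qquad \Inf_e(f):=\|\D_ef\|_2^2,\qquad \Inf(f):=\sum_e\Inf_e(f).
\]
The Fourier weight on the levels $D\le|S|\le d$ is $\W^{[D,d]}(f)$, and $\W^{>d}(f)$ is defined likewise. If $y$ is obtained from $x$ by resampling each coordinate independently with probability $1-\mathrm e^{-t}$, then
\[
\Pop_tf(x):=\E[f(y)\mid x],\qquad \NS_t(f):=\Prob[f(x)\ne f(y)].
\]
Finally, $\varphi$ and $\Phi$ are the standard Gaussian density and distribution function, and $\Iso:=\varphi\circ\Phi^{-1}$ is the Gaussian isoperimetric profile.

\subsection{Our results}

\subsubsection*{Majority is stablest}

Our first result locates the noise rate below which counting edges stops being optimal.

\begin{theorem}\label{thm:MIS}
Let $\mu\in(0,1)$ and let $t_n>0$ tend to $0$.
\begin{enumerate}
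\item[(i)] If $t_n\Lambda^2\to\infty$, then all properties $f_n$ with $\Prob[f_n=1]\to\mu$ satisfy
\begin{equation}\label{eq:MIS}
\NS_{t_n}(f_n)\ge\Big(\frac{2\,\Iso(\mu)}{\sqrt\pi}-o(1)\Big)\sqrt{t_n}.
\end{equation}
Thresholds of the number of edges attain equality.
\item[(ii)] If $t_n\Lambda^2\to0$, then there are monotone properties $f_n$ with $\Prob[f_n=1]\to\mu$ and $\NS_{t_n}(f_n)=o(\sqrt{t_n})$.
\end{enumerate}
\end{theorem}

\begin{remark}
For graphs the critical rate is $\ln^{-4}n$. For rates bounded away from $0$, the optimality of majority is the theorem of Mossel, O'Donnell and Oleszkiewicz \cite{MOO}. Its quantitative form does not reach the rate $1/\ln n$.
\end{remark}

\subsubsection*{Bourgain-type inequalities}

Up to a constant factor, we can treat every noise rate and every variance.

\begin{theorem}\label{thm:NS}
For every property $f$ and every $t\in(0,1]$,
\begin{equation}\label{eq:NS}
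\NS_t(f)\gtrsim\Var(f)\min\{\sqrt t,\ t\Lambda\}.
\end{equation}
For each $t$, the reverse inequality holds for some monotone property with $\Var(f)\gtrsim1$.
\end{theorem}

The lower bound persists when edges are present with probability $\beta$. In the next statement, resampling and variance refer to that measure.

\begin{theorem}\label{thm:NS-biased}
For every property $f$, every $\beta\in(0,\frac12]$ and every $t\in(0,1]$,
\[
\NS^{\beta}_t(f)\gtrsim\Var_\beta(f)\min\Big\{\sqrt t,\ \frac{t\Lambda}{\ln^\alpha(1/\beta)}\Big\}.
\]
\end{theorem}

\begin{remark}
As $t\to0$, the ratio $\NS_t^\beta(f)/t$ tends to $2\beta(1-\beta)$ times the expected number of pivotal edges. Since $\beta\ln^\alpha(1/\beta)$ is bounded, that number is $\gtrsim\Var_\beta(f)\Lambda$. This is the influence theorem of \cite{OAI1,OAI2}, uniformly in $\beta$.
\end{remark}

\subsubsection*{$L^p$ isoperimetric inequalities}

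\begin{theorem}\label{thm:Lp}
For every property $f$ and every $p\in[1,2]$,
\[
\|\,|\nabla f|\,\|_p^p\gtrsim\Var(f)\min\{\Lambda^{p/2},\ n^{(p-1)/4}\}.
\]
\end{theorem}

\begin{remark}
The bound $\|\,|\nabla f|\,\|_p^p\gtrsim\Var(f)\Lambda^{p/2}$ therefore holds for $p-1\ge C\ln\ell/\ell$. It is attained by the property of Lemma~\ref{lem:subgraph}. Majority violates it for $p-1\le c\ln\ell/\ell$, by \eqref{eq:majority}. Estimate \eqref{eq:OAI} and its hypergraph version, combined with $\Inf(f)\le N^{1-p/2}\|\,|\nabla f|\,\|_p^p$, reach only $p>2-\frac1{4r}$.
\end{remark}

\subsubsection*{Level and Eldan--Gross inequalities}

The endpoint $p=1$ requires the optimal form of \eqref{eq:OAI}.

\begin{theorem}\label{thm:level}
For every property $f$ and $1\le d\le c\Lambda$,
\begin{equation}\label{eq:level}
\W^{[1,d]}(f)\lesssim\exp\big(C(d/\ell)^{1/\alpha}\big)\,\frac{\Inf(f)}{\sqrt{n\ell}}.
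\end{equation}
Conversely, for $C\ell\le d\le c\Lambda$ there is a monotone property with $\W^{[1,d]}(f)\ge\frac12$ and $\Inf(f)\lesssim\exp(-c(d/\ell)^{1/\alpha})\sqrt{n\ell}$.
\end{theorem}

For $K\ge1$, define the nonincreasing function
\[
\Theta(K):=\ln\Big(2+\frac{\sqrt N}K\Big)\cdot\min\Big\{\ell^{\alpha-1},\ \ln^\alpha\Big(2+\frac{\sqrt{n\ell}}K\Big)\Big\}.
\]
The first factor comes from \eqref{eq:EG}, and the second is the gain from symmetry.

\begin{theorem}\label{thm:EG}
Every property with $\Inf(f)\le K\Var(f)$ satisfies
\begin{equation}\label{eq:newEG}
\|\,|\nabla f|\,\|_1\gtrsim\Var(f)\sqrt{\Theta(K)}.
\end{equation}
Conversely, for $C\Lambda\le K\le N^{2/5}$ there is a monotone property with $\Var(f)\ge\frac34$, $\Inf(f)\le K\Var(f)$ and $\|\,|\nabla f|\,\|_1\lesssim\sqrt{\Theta(K)}$.
\end{theorem}

\begin{remark}
For graphs and $K$ in this range, the least possible value of $\|\,|\nabla f|\,\|_1/\Var(f)$ is therefore of order
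\[
\min\Big\{\ln n,\ \sqrt{\ln n}\,\ln\Big(2+\frac{\sqrt{n\ln n}}K\Big)\Big\}.
\]
It has order $\ln n$ up to $K=\sqrt n\,\mathrm e^{-\sqrt{\ln n}}$, and falls to the Eldan--Gross value $\sqrt{\ln n}$ at $K=\sqrt{n\ln n}$. For $K>N^{2/5}$, inequality \eqref{eq:newEG} is a consequence of \eqref{eq:EG}, and we do not claim sharpness there.
\end{remark}

\begin{corollary}\label{cor:BKS}
If properties $f_n$ satisfy $\Inf(f_n)\le\sqrt n\exp(-\ell^{1/r})$, then $\operatorname{Cov}(f_n,\Pop_{t_n}f_n)\to0$ whenever $t_n\Lambda\to\infty$. This becomes false if $\ell^{1/r}$ is replaced by any nonnegative sequence that is $o(\ell^{1/r})$.
\end{corollary}

\subsubsection*{Vertex hypercontractivity}

A Fourier support $S\subseteq E$ is itself a hypergraph, whose vertices are those covered by its edges. Theorem~\ref{thm:level} relies on a rooted version of the following inequality.

\begin{theorem}\label{thm:hyper}
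Let $a\ge1$ and $d\le c\min\{\Lambda,a^\alpha\ell\}$. Let $g:\cube^E\to\R$ be invariant, and suppose that every $S$ with $\widehat g(S)\ne0$ has at most $d$ edges and no vertex of degree less than $a$. Then
\[
\|g\|_4\le2^{1+rd/a^\alpha}\|g\|_2 .
\]
\end{theorem}

\begin{remark}
Bonami's inequality gives the factor $3^{d/2}$. For graphs, a minimum degree of $a$ thus lowers the effective Fourier degree from $d$ to $O(d/a^2)$.
\end{remark}

\subsection{Proof outline: light and heavy vertices}

We describe the case of graphs. Call a vertex of a support $S$ \emph{light} if its degree in $S$ is less than a parameter $a$, and \emph{heavy} otherwise.

To use light vertices, we fix all edges that avoid a random vertex block $B$. This restriction, and the idea of catching $S$ at a single vertex of low degree, are due to \cite{OAI1}. After the restriction, each vertex of $B$ contributes an independent copy of one polynomial of degree less than $a$. A sum of at least $9^a$ such copies has bounded kurtosis. Testing $f$ against these sums, rather than against single edges, yields
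\[
\W^{[1,c\ln^2n]}(f)\lesssim\NS_t(f)/\sqrt t\qquad(n^{-1/2}\le t\le1),
\]
with no loss from hypercontractivity. Theorems~\ref{thm:NS}--\ref{thm:Lp} follow.

The estimate improves as the number of vertices of $S$ grows. Consequently, a property that is as stable as majority at one rate $t\gg\ln^{-4}n$ has almost all of its weight on bounded levels. Bobkov's inequality then supplies the sharp constant in Theorem~\ref{thm:MIS}.

Comparison with $\Inf(f)$ corresponds to $t=1/n$. Here only one copy is available, and a factor $3^a$ is lost. We can afford only $a\approx\sqrt{d/\ln n}$, and a graph with $d$ edges may have no light vertex at this threshold. However, a graph with few light vertices cannot be cut into many pieces by deleting a few vertices. In the expansion of $\E g^4$, each vertex shared by three or more supports costs a factor $n^{-1/2+o(1)}$, and the pieces that remain must be matched whole. This gives Theorem~\ref{thm:hyper} and handles the remaining supports. Maximum codegree properties show that the balance between the two cases is optimal.

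\section{Preliminaries}

We refer to \cite{OD} for general background.

\subsection{Fourier analysis}

Write $f=\sum_{S\subseteq E}\widehat f(S)\chi_S$, where $\chi_S=\prod_{e\in S}x_e$. If $f$ is invariant, then $\widehat f(S)$ depends only on the isomorphism type of $S$, and $\Inf_e(f)=\Inf(f)/N$. Let $V(S)$ be the vertex set of $S$ and $v(S):=|V(S)|$. Then
\begin{equation}\label{eq:vertices}
|S|^{1/r}\le v(S)\le r|S| .
\end{equation}
Given $a>0$, a vertex of $V(S)$ is \emph{$a$-light} if it lies in fewer than $a$ edges of $S$, and \emph{$a$-heavy} otherwise. There are at most $r|S|/a$ heavy vertices.

For Boolean $f$ we have $\NS_t(f)=\frac12\sum_S(1-\mathrm e^{-t|S|})\widehat f(S)^2$. Hence $\NS_t(f)/t$ is nonincreasing in $t$, and
\begin{equation}\label{eq:NS-Fourier}
2\NS_t(f)\le\sum_S\min\{1,t|S|\}\widehat f(S)^2\le4\NS_t(f).
\end{equation}
In particular, for $d>0$,
\begin{equation}\label{eq:NS-basic}
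\NS_t(f)\le t\Inf(f),\qquad \W^{>d}(f)\le\frac{4\NS_t(f)}{\min\{1,td\}} .
\end{equation}

\subsection{Functional inequalities}

\begin{proposition}[Bonami; {\cite[Chapter 9 and Theorem 10.21]{OD}}]\label{prop:Bonami}
A real function $g$ of degree at most $d$ satisfies $\|g\|_4^4\le9^d\|g\|_2^4$. Under the product measure with bias $\beta\le\frac12$, the same holds with $9/\beta$ in place of $9$.
\end{proposition}

\begin{proposition}[Bobkov \cite{Bob}]\label{prop:Bobkov}
Every $g:\cube^E\to[0,1]$ satisfies $\Iso(\E g)\le\E\sqrt{\Iso(g)^2+|\nabla g|^2}$.
\end{proposition}

The next lemma is known. Its Gaussian prototype is due to Ledoux \cite{Led}, and bounds of this kind on the cube appear in \cite{EKLM,HL}.

\begin{lemma}\label{lem:gradient}
For Boolean $f$, $p\in[1,2]$ and $t>0$, we have $\NS_t(f)\le t^{p/2}\|\,|\nabla f|\,\|_p^p$. Consequently, $\W^{>d}(f)\le4d^{-p/2}\|\,|\nabla f|\,\|_p^p$ for $d>0$.
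\end{lemma}

\begin{proof}
The first-order case of the interpolation bound in \cite[Section 3.2]{HL} gives
\[
\|\,|\nabla\Pop_sf|\,\|_2^2\le(\mathrm e^{4s}-1)^{p/2-1}\|\,|\nabla f|\,\|_p^p\qquad(s>0).
\]
Therefore
\[
\NS_t(f)=\int_0^{t/2}\|\,|\nabla\Pop_sf|\,\|_2^2\,ds\le\frac{(2t)^{p/2}}{2p}\|\,|\nabla f|\,\|_p^p\le t^{p/2}\|\,|\nabla f|\,\|_p^p .
\]
For the second claim, take $t=1/d$ in \eqref{eq:NS-basic}.
\end{proof}

\section{Vertex blocks and light vertices}

\subsection{The block estimate}

\begin{proposition}\label{prop:block}
Let $f$ be a property, let $a,b>0$, and let $v,k$ be positive integers with $2vk\le n$. Let $\mathcal F$ be a family of supports, each having at most $v$ vertices, of which at least $b$ are $a$-light. Then
\[
\sum_{S\in\mathcal F}\widehat f(S)^2\lesssim\Big(1+\frac{9^a}k\Big)^{1/2}\,\frac{\sqrt v}b\cdot\frac{\NS_{k/n}(f)}{\sqrt{k/n}} .
\]
\end{proposition}

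\begin{proof}
Put $m:=\lfloor n/(2v)\rfloor$, so that $m\ge k$ and $m\ge n/(4v)$. Fix $B\subseteq[n]$ of size $m$. Let $z$ denote the coordinates of the edges disjoint from $B$. For $u\in B$, let $y_u$ denote the coordinates of the edges that meet $B$ exactly in $u$. Define
\[
\psi_u:=\sum_{S:\ V(S)\cap B=\{u\},\ u\text{ is $a$-light in }S}\widehat f(S)\chi_S .
\]
For fixed $z$, this is the orthogonal projection of $f$ onto the nonconstant characters of $y_u$ of degree less than $a$. Permutations of $B$ preserve $f$ and fix every coordinate of $z$. Hence, given $z$, the $\psi_u$ are independent, identically distributed and centered.

For $U\subseteq B$ of size $k$, set
\[
\Psi:=\sum_{u\in U}\psi_u,\qquad F_U:=\E[f\mid z,(y_u)_{u\in U}]-\E[f\mid z].
\]
Expanding the fourth power and applying Proposition~\ref{prop:Bonami} to each $\psi_u$ gives
\begin{equation}\label{eq:kurtosis}
\E[\Psi^4\mid z]\le\kappa\,\E[\Psi^2\mid z]^2,\qquad\kappa:=3+9^a/k .
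\end{equation}
Moreover, $\E[F_U\Psi\mid z]=\E[f\Psi\mid z]=\E[\Psi^2\mid z]$.

We bound $F_U$ in two norms. The block $B$ contains $\lfloor m/k\rfloor$ disjoint sets of size $k$. Given $z$, the corresponding functions $F_U$ are projections of $f$ onto mutually orthogonal subspaces, and by symmetry they have equal norms. Since $f^2=1$,
\[
\E[F_U^2\mid z]\le1/\lfloor m/k\rfloor\le2k/m .
\]
Next, let $\bar f$ be the average of $f$ over all edges that meet $U$. Then $F_U=\E[f-\bar f\mid z,(y_u)_{u\in U}]$. A $\cube$-valued variable has mean absolute deviation equal to its variance, so
\[
\|F_U\|_1\le\|f-\bar f\|_1=\|f-\bar f\|_2^2=\sum_{S:\,V(S)\cap U\ne\varnothing}\widehat f(S)^2\le4r\NS_{k/n}(f).
\]
For the last step, note that the sum is the same for all $k$-sets $U\subseteq[n]$. A uniformly random one meets $V(S)$ with probability at most $\min\{1,r|S|k/n\}$, and \eqref{eq:NS-Fourier} applies.

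Apply Lemma~\ref{lem:duality} conditionally on $z$, and then average over $z$. This yields
\begin{equation}\label{eq:block-upper}
\sum_{u\in B}\|\psi_u\|_2^2=\frac mk\|\Psi\|_2^2\le\frac mk\sqrt{\frac{2\kappa k}m}\,\|F_U\|_1\lesssim\sqrt{\frac{\kappa m}k}\,\NS_{k/n}(f).
\end{equation}

Finally, choose $B$ uniformly at random. For $S\in\mathcal F$ and each light vertex $u$ of $S$,
\[
\Prob[V(S)\cap B=\{u\}]\ge\frac mn\Big(1-(v-1)\frac{m-1}{n-1}\Big)\ge\frac m{2n}.
\]
The expectation of the left side of \eqref{eq:block-upper} is thus at least $\frac{bm}{2n}\sum_{S\in\mathcal F}\widehat f(S)^2$. The claim follows from $m\ge n/(4v)$.
\end{proof}

\subsection{A spectral estimate from one noise rate}

\begin{proposition}\label{prop:tail}
There is $c_0>0$ such that every property $f$ satisfies, for $t\in[n^{-1/2},1]$ and $D\ge1$,
\[
\W^{[D,c_0\Lambda]}(f)\lesssim\NS_t(f)\Big(1+\frac{D^{-1/(2r)}}{\sqrt t}\Big).
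\]
\end{proposition}

\begin{proof}
Let $a:=\ell/(2\ln9)$, define $c_0$ by $c_0\Lambda=(a/(2r))^\alpha$, and put $k:=\lceil tn\rceil$. Then $9^a=\sqrt n\le k$. Also $t\le k/n\le2t$, so $\NS_{k/n}(f)\le2\NS_t(f)$.

Suppose that $D\le|S|\le c_0\Lambda$. By \eqref{eq:vertices}, the number of $a$-heavy vertices of $S$ is at most
\[
\frac{r|S|}a=\frac{r|S|^{1/\alpha}}a\,|S|^{1/r}\le\frac{v(S)}2 .
\]
Let $\mathcal F_j$ consist of those $S$ with $2^{j-1}<v(S)\le2^j$. Its members have at least $2^{j-2}$ light vertices, and it is empty unless $2^j\ge D^{1/r}$.

If $2^{j+1}k\le n$, Proposition~\ref{prop:block} bounds the weight of $\mathcal F_j$ by $C2^{-j/2}\NS_t(f)/\sqrt t$. These bounds sum to $O(D^{-1/(2r)}\NS_t(f)/\sqrt t)$. In every other class, $v(S)>n/(4k)\ge1/(8t)$, and hence $|S|>1/(8rt)$. By \eqref{eq:NS-basic}, such supports have total weight $O(\NS_t(f))$.
\end{proof}

\section{Hypercontractivity for supports with few light vertices}

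For $S\subseteq E$ and $X\subseteq[n]$, call two edges of $S$ adjacent if they share a vertex outside $X$. The connected components of this relation are the \emph{$X$-pieces} of $S$, and $\pi(S,X)$ denotes their number. An edge contained in $X$ forms a piece by itself.

\subsection{Counting pieces}

\begin{lemma}\label{lem:pieces}
Let $a\ge1$. If $S$ has at most $d$ edges and at most $b$ vertices that are $a$-light, then for every $X\subseteq[n]$,
\[
\pi(S,X)\le\Big(b+\frac{rd}{a^\alpha}\Big)+\Big(d^{1/\alpha}+\frac{rd}{a^\alpha}\Big)|X| .
\]
\end{lemma}

\begin{proof}
At most $\min\{|X|^r,d\}\le|X|d^{1/\alpha}$ edges of $S$ lie inside $X$. Every other piece has a nonempty set of vertices outside $X$, which we call its private vertices. Distinct pieces have disjoint sets of private vertices, so at most $b$ pieces have a light one.

Consider a piece with $w\ge1$ private vertices, all of them heavy. Every edge of $S$ through a private vertex belongs to the piece. Hence $a\le(w+|X|)^{r-1}$, and so $w(1+|X|)\ge w+|X|\ge a^{1/(r-1)}$. There are at most $rd/a$ heavy vertices in all, so there are at most $(1+|X|)\,rd/a^\alpha$ such pieces.
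\end{proof}

\subsection{The fourth moment}

Sorting moments by vertex overlaps is classical for counts of fixed subgraphs \cite{Jan}. The following argument controls all isomorphism types at once, including types that grow with $n$.

\begin{proposition}\label{prop:fourth}
Let $R\subseteq[n]$ with $|R|\le r$, and let $g:\cube^E\to\R$ be invariant under the permutations that fix $R$ pointwise. Let $\lambda_0\ge0$ and $0\le\lambda\le\ell/12$. Suppose that every $S$ with $\widehat g(S)\ne0$ satisfies $v(S)\le n^{1/8}$ and $\pi(S,X)\le\lambda_0+\lambda|X|$ for all $X\supseteq R$. Then
\[
\|g\|_4^4\le2\cdot16^{\lambda_0+\lambda|R|}\,\|g\|_2^4 .
\]
\end{proposition}

\begin{proof}
We have $\E g^4=\sum\prod_{i=1}^4\widehat g(S_i)$, summed over the quadruples in which every edge lies in $0$, $2$ or $4$ of the $S_i$. Given such a quadruple, let $T_{ij}$ be the set of edges that lie in exactly $S_i$ and $S_j$, and let $T_0$ be the set of edges that lie in all four. Each $S_i$ is the disjoint union of four of these seven sets.

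Let $Y$ be the set of vertices outside $R$ that belong to at least three of the $V(S_i)$. Put $Y_i:=Y\cap V(S_i)$ and $X:=R\cup Y$. A vertex outside $X$ that is covered at all lies in exactly two of the sets, say $V(S_i)$ and $V(S_j)$, and every edge of the quadruple through it then belongs to $T_{ij}$. It follows that each of the four parts of $S_i$ is a union of $X$-pieces of $S_i$.

Fix $(Y_1,\dots,Y_4)$, which determines $Y$ and $X$. For $A_0,\dots,A_3\subseteq E$ with union $S$, define $G_i(A_0,\dots,A_3):=|\widehat g(S)|$ if the $A_j$ are pairwise disjoint unions of $X$-pieces of $S$ and $Y_i\subseteq V(S)$. Otherwise let $G_i:=0$. The quadruples with this pattern contribute at most
\begin{multline*}
\sum_T G_1(T_0,T_{12},T_{13},T_{14})\,G_2(T_0,T_{12},T_{23},T_{24})\\
\times G_3(T_0,T_{13},T_{23},T_{34})\,G_4(T_0,T_{14},T_{24},T_{34})\le\prod_{i=1}^4\|G_i\|,
\end{multline*}
where the seven indices run freely over subsets of $E$, and $\|\cdot\|$ is the Euclidean norm of an array. To see the inequality, fix $T_0$. Apply Cauchy--Schwarz to the sum of $G_1G_2$ over $T_{12}$, to the sum of $G_3G_4$ over $T_{34}$, and then to the remaining four indices. This gives $\prod_i\|G_i(T_0,\cdot)\|$. H\"older's inequality bounds the sum of these products over $T_0$ by $\prod_i\|G_i\|$.

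The pieces of $S$ can be distributed among four parts in $4^{\pi(S,X)}$ ways. Hence
\[
\|G_i\|^2\le4^{\lambda_0+\lambda|X|}\sum_{S:\,Y_i\subseteq V(S)}\widehat g(S)^2\le4^{\lambda_0+\lambda|X|}\,(2n^{-7/8})^{|Y_i|}\,\|g\|_2^2 .
\]
In the second step we used invariance to replace $Y_i$ by a uniformly random subset of $[n]\setminus R$ of the same size.

Each vertex of $Y$ lies in at least three of the $Y_i$. Thus $\sum_i|Y_i|\ge3|Y|$, and there are at most $5^j\binom nj$ patterns with $|Y|=j$. Summing over patterns gives
\[
\E g^4\le16^{\lambda_0+\lambda|R|}\Big(1+5\cdot16^\lambda(2n^{-7/8})^{3/2}\Big)^n\|g\|_2^4 .
\]
Since $16^\lambda\le n^{1/4}$, the middle factor is $\exp(O(n^{-1/16}))\le2$.
\end{proof}

\section{Extremal properties}

Three families of monotone properties show that our inequalities are sharp. The first is majority, which equals $1$ when $\sum_ex_e>0$. Its gradient vanishes unless $|\sum_ex_e|\le2$, an event of probability $O(N^{-1/2})$. Hence its variance is $\gtrsim1$, and
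\begin{equation}\label{eq:majority}
\|\,|\nabla\mathrm{Maj}|\,\|_p^p\lesssim N^{(p-1)/2}\qquad(1\le p\le2).
\end{equation}

\subsection{Small subgraphs}

The second family is a variant of the clique example of \cite{FK}.

\begin{lemma}\label{lem:subgraph}
For every $\mu\in(0,1)$ there is a monotone property with $|\Prob[f=1]-\mu|\le1/n$ and $\Inf(f)\lesssim\Lambda$. It satisfies $\|\,|\nabla f|\,\|_p^p\lesssim\Lambda^{p/2}$ for $p\in[1,2]$.
\end{lemma}

\begin{proof}
Let $k$ be the least positive integer with $m:=\lfloor\frac12\binom kr\rfloor\ge2k\log_2n$. Then $k\lesssim\ell^{1/(r-1)}$ and $m\lesssim\Lambda$. List the isomorphism types of hypergraphs with $m$ edges on $k$ vertices. Each type is contained in $x$ with probability at most $n^k2^{-m}\le1/n$. On the other hand, each of $\lfloor n/k\rfloor$ disjoint $k$-sets spans at least $m$ edges with probability at least $\frac12$, independently. So some type occurs with probability at least $1-1/n$.

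For a suitable $j$, the property of containing one of the first $j$ types therefore has probability within $1/n$ of $\mu$. A hypergraph with this property has at most $m$ pivotal edges, whence $\Inf(f)\le2m$. The last claim is Jensen's inequality.
\end{proof}

\subsection{Maximum codegree}

\begin{lemma}\label{lem:codegree}
Let $h_0:=\max\{18,r\}$, let $h\ge h_0$ be an integer with $h^r\le\ell^{\alpha-1}$, and put $q:=\binom h{r-1}$. There is a monotone property with
\[
\Var(f)\ge\tfrac34,\qquad\|\,|\nabla f|\,\|_1\lesssim\sqrt{h^r\ell},\qquad\Inf(f)\lesssim2^{-q/3}\sqrt{n\ell}.
\]
\end{lemma}

\begin{proof}
For an $h$-set $A\subseteq[n]$, call $u\notin A$ a neighbor of $A$ if all $q$ edges $T\cup\{u\}$ with $T\in\binom A{r-1}$ are present. The number $Z_A$ of neighbors is binomial with parameters $n-h$ and $\theta:=2^{-q}$. Let $\nu$ and $\sigma^2$ be its mean and variance, and let $M:=\binom nh$. Since $h\le q\le h^{r-1}\le\ell^{1/r}$, we have $\sigma^2\asymp\nu\asymp n\theta=n^{1-o(1)}$. All estimates below are uniform in $h$.

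Let $\tau$ be the least integer with $P:=\Prob[Z_A\ge\tau]\le1/(2M)$, and write $\tau=\nu+z\sigma$. Lemma~\ref{lem:binomial} gives $z\asymp\sqrt{\ln M}\asymp\sqrt{h\ell}$ and $P\asymp\varphi(z)/z$. It also gives
\begin{equation}\label{eq:local}
\Prob[Z_A=i]\asymp zP/\sigma\qquad\text{for integers }i\text{ with }|i-\tau|\le h.
\end{equation}
Since $hz/\sigma\to0$, we obtain $\Prob[Z_A\ge\tau-h]=(1+o(1))P$ and $MP\to\frac12$. Let $Q$ count the sets $A$ with $Z_A\ge\tau$, and let $f=1$ exactly when $Q\ge1$.

\emph{The variance.} Let $|A\cap A'|=j<h$. Let $Z^*_A$ and $Z^*_{A'}$ count only the neighbors outside $A\cup A'$, which lowers each count by at most $h$. If $j=0$, these two variables are independent. Disjoint pairs therefore contribute at most $\frac14+o(1)$ to $\E Q^2$.

Now let $j\ge1$ and $\varrho:=2^{j-h}$. At least $h-j$ members of $\binom{A'}{r-1}$ are not contained in $A$. A given vertex outside $A\cup A'$ is thus a neighbor of both sets with probability at most $\theta\varrho$. Hence $Z_A^*+Z_{A'}^*$ is a sum of independent variables in $[0,2]$, with mean at most $2\nu$ and variance at most $2\sigma^2(1+\varrho)$. By Bernstein's inequality,
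\[
\Prob[Z_A,Z_{A'}\ge\tau]\le\exp\Big(-\frac{(z\sigma-h)^2}{\sigma^2(1+\varrho)+z\sigma}\Big)=\exp\Big(-\frac{z^2}{1+\varrho}+o(1)\Big)\lesssim z^2M^{-2/(1+\varrho)}.
\]
There are at most $M^2(h^2/n)^j$ such ordered pairs. Furthermore,
\[
M^{2\varrho/(1+\varrho)}\le n^{2h/(2^{h-j}+1)}\le n^{3j/4}.
\]
With $i=h-j$, the last inequality reads $8h\le3(h-i)(2^i+1)$. For $h\ge18$ it is immediate in each of the cases $i=1$, $2\le i\le h/3$ and $h/3<i<h$. The pairs with $1\le j<h$ therefore contribute $O(z^2\sum_{j\ge1}(h^2n^{-1/4})^j)=o(1)$.

Altogether $\E Q\to\frac12$ and $\E Q^2\le\frac34+o(1)$. By Cauchy--Schwarz and the union bound, $\frac14\le\Prob[f=1]\le\frac12$.

\emph{The boundary.} Let $f_A$ be the $\cube$-valued indicator of $Z_A\ge\tau$. An edge that is pivotal for $f$ is pivotal for some $f_A$, so $|\nabla f|^2\le\sum_A|\nabla f_A|^2$ and $|\nabla f|\le\sum_A|\nabla f_A|$. The gradient of $f_A$ vanishes unless $Z_A\in\{\tau-1,\tau\}$, and exactly $q\tau$ edges are pivotal when $Z_A=\tau$. By \eqref{eq:local} and $\tau\asymp\sigma^2$,
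\[
\Inf(f_A)=2q\tau\,\Prob[Z_A=\tau]\lesssim q\sigma zP,\qquad\|\,|\nabla f_A|\,\|_1\lesssim\big(\Inf(f_A)\,zP/\sigma\big)^{1/2}\lesssim\sqrt q\,zP .
\]
Summing over $A$ gives $\|\,|\nabla f|\,\|_1\lesssim\sqrt{qh\ell}\le\sqrt{h^r\ell}$ and $\Inf(f)\lesssim q\sqrt{h\theta n\ell}\lesssim2^{-q/3}\sqrt{n\ell}$.
\end{proof}

\section{Proofs of main theorems}

\subsection{Bourgain-type and $L^p$ inequalities}

\begin{proof}[Proof of Theorem~\ref{thm:NS}]
Let $t_0:=n^{-1/2}$. For $t\ge t_0$, Proposition~\ref{prop:tail} with $D=1$ and \eqref{eq:NS-basic} give
\[
\Var(f)=\W^{[1,c_0\Lambda]}(f)+\W^{>c_0\Lambda}(f)\lesssim\NS_t(f)\Big(\frac1{\sqrt t}+\frac1{t\Lambda}\Big),
\]
which is \eqref{eq:NS}. For $t<t_0$, we have $\NS_t(f)/t\ge\NS_{t_0}(f)/t_0\gtrsim\Var(f)\min\{n^{1/4},\Lambda\}=\Var(f)\Lambda$.

For the converse, majority has $\NS_t\lesssim\sqrt t$ by \eqref{eq:majority} and Lemma~\ref{lem:gradient}. The property of Lemma~\ref{lem:subgraph} with $\mu=\frac12$ has $\NS_t\lesssim t\Lambda$ by \eqref{eq:NS-basic}.
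\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:NS-biased}]
Replace $\chi_S$ by the product of the standardized coordinates in $S$. The Fourier formula for $\NS_t$, and hence \eqref{eq:NS-Fourier} and \eqref{eq:NS-basic}, are unchanged. The proof of Proposition~\ref{prop:block} uses only that the coordinates are independent and identically distributed, except in \eqref{eq:kurtosis}, where $9$ becomes $9/\beta$. In the proof of Proposition~\ref{prop:tail}, take $a:=\ell/(2\ln(9/\beta))$. The conclusion then holds with $c_0\Lambda$ replaced by $(a/(2r))^\alpha\asymp\Lambda/\ln^\alpha(1/\beta)$, with constants independent of $\beta$. The preceding proof now applies with this cutoff.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Lp}]
Take $t=n^{-1/2}$ and $D=1$ in Proposition~\ref{prop:tail}, and use both parts of Lemma~\ref{lem:gradient}. This gives
\[
\Var(f)=\W^{[1,c_0\Lambda]}(f)+\W^{>c_0\Lambda}(f)\lesssim\big(n^{-(p-1)/4}+\Lambda^{-p/2}\big)\|\,|\nabla f|\,\|_p^p .\qedhere
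\]
\end{proof}

\subsection{Majority is stablest}

We first reduce to bounded Fourier levels. We then test random restrictions against their linear parts, a device also used in \cite{KKO,EKLM}.

\begin{proof}[Proof of Theorem~\ref{thm:MIS}]
Write $f=f_n$ and $t=t_n$. For (ii), the property of Lemma~\ref{lem:subgraph} has $\NS_t(f)\lesssim t\Lambda=o(\sqrt t)$.

We turn to (i), where eventually $t\ge\Lambda^{-2}\ge n^{-1/2}$. Let $L:=N^{-1/2}\sum_ex_e$. If $f$ is an increasing threshold of $L$, then $\langle f,L\rangle\to2\Iso(\mu)$ by the central limit theorem. The equality case of Lemma~\ref{lem:linear} then gives equality in \eqref{eq:MIS}. It remains to prove the lower bound.

\emph{Step 1: reduction to bounded levels.} Since $2\Iso(\mu)/\sqrt\pi<1$, we may discard the indices with $\NS_t(f)>\sqrt t$. For the others, Proposition~\ref{prop:tail} and \eqref{eq:NS-basic} give, for each fixed $D\ge1$,
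\begin{equation}\label{eq:tight}
\W^{>D}(f)\lesssim D^{-1/(2r)}+\sqrt t+\frac1{\sqrt t\,\Lambda}=D^{-1/(2r)}+o(1).
\end{equation}
Fix $s\in(0,1)$ and an integer $D\ge1$. Below, $o(1)$ refers to $n\to\infty$ with $s$ and $D$ fixed. Let $g$ be the part of $f$ of degree at most $D$, and let $\eta:=\|f-g\|_2$. By invariance, $\|\D_eg\|_2^2\le D/N$. Proposition~\ref{prop:Bonami} gives
\begin{equation}\label{eq:deloc}
\sum_e\|\D_eg\|_4^4\le9^DD^2/N=:\xi^4 .
\end{equation}
Note that $\sqrt\xi=o(t)$.

\emph{Step 2: restrictions.} Let $A\subseteq E$ contain each edge independently with probability $\rho:=1-\mathrm e^{-s}$, and let $x$ be uniform. Let $f_{A,x}$ and $g_{A,x}$ be obtained by fixing the coordinates outside $A$ according to $x$. Denote their vectors of level-one Fourier coefficients by $w'$ and $w$, respectively. Thus $w_e$ is the average of $\D_eg$ over the coordinates in $A$. By Parseval's identity, Jensen's inequality and \eqref{eq:deloc},
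\[
\E|w|^2\le1,\qquad\E|w-w'|\le\eta,\qquad\E\|w\|_\infty\le\xi .
\]
Define $t'$ by $1-\mathrm e^{-t}=\rho(1-\mathrm e^{-t'})$. Then $t'=(1+o(1))t/\rho$ and $\NS_t(f)=\E\NS_{t'}(f_{A,x})$. When $|w|\ge\sqrt\xi$, Lemma~\ref{lem:linear} with $\zeta=w/|w|$ gives
\[
\NS_{t'}(f_{A,x})\ge\sqrt{t'/\pi}\,\big(|w|-|w-w'|-\sqrt\xi\big)-C\Big(t'^{3/2}+\frac{\|w\|_\infty}{\sqrt{\xi t'}}\Big).
\]
When $|w|<\sqrt\xi$, this holds because the right side is negative. Taking expectations yields
\begin{equation}\label{eq:step2}
\sqrt{\pi/t}\,\NS_t(f)\ge\frac{\E|w|-\eta}{\sqrt\rho}-o(1).
\end{equation}

\emph{Step 3: comparison with the gradient.} Let $\Gamma_e:=\Pop_s\D_eg(x)$, and let $\Gamma_A$ be the restriction of the vector $\Gamma$ to $A$. Since $\D_eg$ does not depend on $x_e$, averaging over $A$ gives $\E_A[\mathbf 1_{e\in A}w_e]=\rho\,\Gamma_e$. With $\epsilon:=\big||\Gamma_A|-\sqrt\rho\,|\Gamma|\big|$, it follows that
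\[
\rho|\Gamma|^2\le\E_A\big[|w||\Gamma_A|\big]\le\sqrt\rho\,|\Gamma|\,\E_A|w|+\E_A\big[|w|\epsilon\big].
\]
We have $\E_A\epsilon^4\le\E_A(|\Gamma_A|^2-\rho|\Gamma|^2)^2\le\sum_e\Gamma_e^4$. By \eqref{eq:deloc}, $\E\epsilon^4\le\xi^4$, and so $\E[|w|\epsilon]\le\xi$. Divide the last display by $|\Gamma|$ where $|\Gamma|\ge\sqrt\xi$, and average over $x$. This gives
\[
\rho\,\E|\Gamma|\le\sqrt\rho\,\E|w|+2\sqrt\xi .
\]
Now $|\Gamma|=\mathrm e^s|\nabla\Pop_sg|$, and $\|\,|\nabla\Pop_s(f-g)|\,\|_2\le\eta/\sqrt s$ by Parseval's identity. Since $\rho\ge s/2$, inequality \eqref{eq:step2} becomes
\begin{equation}\label{eq:step3}
\sqrt{\pi/t}\,\NS_t(f)\ge\|\,|\nabla\Pop_sf|\,\|_1-3\eta/\sqrt s-o(1).
\end{equation}

\emph{Step 4: isoperimetry.} Apply Proposition~\ref{prop:Bobkov} to $(1+\Pop_sf)/2$. Using $\Iso(u)\le\sqrt{u(1-u)}$, we get
\[
\|\,|\nabla\Pop_sf|\,\|_1\ge2\,\Iso(\Prob[f=1])-\big(1-\|\Pop_sf\|_2^2\big)^{1/2}.
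\]
By \eqref{eq:tight}, $1-\|\Pop_sf\|_2^2\le2\sqrt s+\W^{>1/\sqrt s}(f)\lesssim s^{1/(4r)}+o(1)$, and $\eta\lesssim D^{-1/(4r)}+o(1)$. Substituting in \eqref{eq:step3},
\[
\liminf_{n\to\infty}\sqrt{\pi/t}\,\NS_t(f)\ge2\,\Iso(\mu)-Cs^{1/(8r)}-CD^{-1/(4r)}/\sqrt s .
\]
Let $D\to\infty$ and then $s\to0$.
\end{proof}

\subsection{Vertex hypercontractivity and the level inequality}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
By Lemma~\ref{lem:pieces} with $b=0$, Proposition~\ref{prop:fourth} applies with $R=\varnothing$, $\lambda_0=rd/a^\alpha$ and $\lambda=d^{1/\alpha}+rd/a^\alpha$. Indeed, $\lambda\le\ell/12$ when $c$ is small, and $v(S)\le rd\le n^{1/8}$. Take fourth roots.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:level}]
We may assume that $\Inf(f)\le\sqrt{n\ell}$, since $\W^{[1,d]}(f)\le1$. Put $\delta:=1/(100r)$, take $c\le\delta^\alpha$, and set
\[
a:=1+\Big(\frac{rd}{\delta\ell}\Big)^{1/\alpha},\qquad b:=\delta\ell .
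\]
Then $d^{1/\alpha}\le\delta\ell$ and $rd/a^\alpha\le\delta\ell$. We split the supports with $1\le|S|\le d$ into two families.

\emph{At least $b$ light vertices.} Apply Proposition~\ref{prop:block} with $k=1$ and $v=\lfloor rd\rfloor$. Since $\NS_{1/n}(f)\le\Inf(f)/n$ and $\sqrt{rd}\le a\sqrt{\delta\ell}$, this family has weight
\[
\lesssim3^a\,\frac{\sqrt{rd}}{\delta\ell}\cdot\frac{\Inf(f)}{\sqrt n}\lesssim6^a\,\frac{\Inf(f)}{\sqrt{n\ell}},
\]
which has the form required in \eqref{eq:level}.

\emph{Fewer than $b$ light vertices.} Let $g$ be the part of $f$ carried by this family. It is invariant, so $\D_eg$ is invariant under the permutations that fix the vertices of $e$. The supports of $\D_eg$ have the form $S\setminus\{e\}$ with $e\in S$ and $S$ in the family. If $X\supseteq e$, then $\{e\}$ is an $X$-piece of $S$, and deleting it lowers the number of pieces. By Lemma~\ref{lem:pieces}, Proposition~\ref{prop:fourth} applies with $R=e$ and $\lambda_0=\lambda=2\delta\ell$. It gives
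\[
\|\D_eg\|_4^4\le2n^{1/8}\|\D_eg\|_2^4 .
\]
We have $\langle\D_ef,\D_eg\rangle=\|\D_eg\|_2^2$ and $\|\D_ef\|_1=\|\D_ef\|_2^2=\Inf(f)/N$. Lemma~\ref{lem:duality} and $N\gtrsim n^2$ now give
\[
\|g\|_2^2\le\sum_e\|\D_eg\|_2^2\lesssim n^{1/16}\Big(\frac{\Inf(f)}N\Big)^{1/2}\Inf(f)\lesssim n^{-11/16}\ell^{1/4}\Inf(f)\lesssim\frac{\Inf(f)}{\sqrt{n\ell}} .
\]
This proves \eqref{eq:level}.

For the converse, use Lemma~\ref{lem:codegree} with $h:=\lfloor(d/(C_1\ell))^{1/r}\rfloor$, where $C_1\ge1$ is a large constant. This $h$ is admissible for $C_1h_0^r\ell\le d\le\Lambda$. Lemma~\ref{lem:gradient} gives $\W^{>d}(f)\lesssim C_1^{-1/2}$, which is at most $\frac14$ for large $C_1$. Hence $\W^{[1,d]}(f)\ge\frac12$. Finally, $q\gtrsim h^{r-1}\gtrsim(d/\ell)^{1/\alpha}$, which gives the stated bound on $\Inf(f)$.
\end{proof}

\subsection{Eldan--Gross inequality and noise sensitivity}

\begin{proof}[Proof of Theorem~\ref{thm:EG}]
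Put $\Delta:=\sqrt{n\ell}/K$ and $d:=c_1\ell\min\{\ell^{\alpha-1},\ln^\alpha(2+\Delta)\}$, so that $d\gtrsim\Theta(K)$. If the constant $c_1$ is small enough, Theorem~\ref{thm:level} gives
\[
\W^{[1,d]}(f)\lesssim\frac{(2+\Delta)^{1/2}}\Delta\,\Var(f).
\]
Hence there is a constant $\Delta_0$ such that $\W^{>d}(f)\ge\frac12\Var(f)$ whenever $\Delta\ge\Delta_0$. In that case \eqref{eq:newEG} follows from Lemma~\ref{lem:gradient}. If $\Delta<\Delta_0$, then $\Theta(K)\lesssim\ln(2+\sqrt N/K)$. Since $\sum_e\Inf_e(f)^2=\Inf(f)^2/N\le K^2/N$, inequality \eqref{eq:newEG} follows from \eqref{eq:EG}.

For the converse, note that $\ln(2+\sqrt N/K)\asymp\ell$ in the stated range. The property of Lemma~\ref{lem:codegree} has $\Inf(f)/\Var(f)\le C_22^{-q/3}\sqrt{n\ell}$ for a constant $C_2$. Let $h\ge h_0$ be the least integer for which $q=\binom h{r-1}$ satisfies $C_22^{-q/3}\le1/\Delta$. By minimality, $h^{r-1}\lesssim\ln(2+\Delta)$, and so $h^r\lesssim\ln^\alpha(2+\Delta)$.

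If $h^r\le\ell^{\alpha-1}$, that lemma gives a property with $\Inf(f)\le K\Var(f)$ and $\|\,|\nabla f|\,\|_1^2\lesssim h^r\ell\lesssim\Theta(K)$. Otherwise $\Theta(K)\asymp\Lambda$, and the property of Lemma~\ref{lem:subgraph} with $\mu=\frac12$ works, because $K\ge C\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BKS}]
We have $(\Lambda/\ell)^{1/\alpha}=\ell^{1/r}$. For a small constant $c_2$, Theorem~\ref{thm:level} therefore gives $\W^{[1,c_2\Lambda]}(f_n)\lesssim\ell^{-1/2}$. Hence
\[
\operatorname{Cov}(f_n,\Pop_{t_n}f_n)=\sum_{S\ne\varnothing}\mathrm e^{-t_n|S|}\widehat{f_n}(S)^2\lesssim\ell^{-1/2}+\mathrm e^{-c_2t_n\Lambda}\to0 .
\]
Conversely, let $K:=\sqrt n\,\mathrm e^{-\omega_n}$ with $0\le\omega_n=o(\ell^{1/r})$. Then $\Theta(K)=o(\Lambda)$. Take the extremal properties of Theorem~\ref{thm:EG}, and let $t_n:=(\Theta(K)\Lambda)^{-1/2}$. Then $\Inf(f_n)\le K$ and $t_n\Lambda\to\infty$, while Lemma~\ref{lem:gradient} gives $\NS_{t_n}(f_n)\lesssim(t_n\Theta(K))^{1/2}\to0$. The covariance equals $\Var(f_n)-2\NS_{t_n}(f_n)\ge\frac34-o(1)$.
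\end{proof}

\appendix

\section{Auxiliary estimates}

\begin{lemma}\label{lem:duality}
On any probability space, if $\langle F,g\rangle=\|g\|_2^2$ and $\|g\|_4^4\le\kappa\|g\|_2^4$, then $\|g\|_2^2\le\sqrt\kappa\,\|F\|_1\|F\|_2$.
\end{lemma}

\begin{proof}
H\"older's inequality gives $\|g\|_2^2\le\|F\|_{4/3}\,\kappa^{1/4}\|g\|_2$ and $\|F\|_{4/3}^2\le\|F\|_1\|F\|_2$.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $A$ be a finite set, let $F:\cube^A\to\cube$, and let $L=\sum_{e\in A}\zeta_ex_e$ with $|\zeta|=1$. For $t\in(0,1]$,
\[
\NS_t(F)\ge\sqrt{t/\pi}\,\langle F,L\rangle+O\big(t^{3/2}+\|\zeta\|_\infty/\sqrt t\big).
\]
If $F$ is a nondecreasing function of $L$, then equality holds up to the same error.
\end{lemma}

\begin{proof}
Let $(x,y)$ be the exchangeable pair that defines $\NS_t$. Let $\omega:=\operatorname{sgn}(L(y)-L(x))$, with $\operatorname{sgn}0=0$. Then
\[
\NS_t(F)=\tfrac12\E|F(y)-F(x)|\ge\tfrac12\E\big[(F(y)-F(x))\omega\big]=-\E[F(x)\omega],
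\]
with equality when $F$ is a nondecreasing function of $L$.

Given $x$, the difference $L(y)-L(x)$ is a sum of independent terms, each within $2\|\zeta\|_\infty$ of its mean. The sum has mean $-(1-\mathrm e^{-t})L(x)$ and variance $1-\mathrm e^{-2t}$. The Berry--Esseen theorem gives
\[
-\E[\omega\mid x]=2\Phi(\gamma L(x))-1+O(\|\zeta\|_\infty/\sqrt t),\qquad\gamma:=\sqrt{\tanh(t/2)}=\sqrt{t/2}+O(t^{5/2}).
\]
To finish, use $2\Phi(u)-1=\sqrt{2/\pi}\,u+O(|u|^3)$ and $\E L^4\le3$.
\end{proof}

\begin{lemma}[de Moivre--Laplace; {\cite[Chapter 1]{Bol}}]\label{lem:binomial}
Let $Z$ be binomial with mean $\nu$ and variance $\sigma^2\to\infty$. Uniformly for $1\le z\le\sigma^{1/4}$,
\[
\Prob[Z\ge\nu+z\sigma]=(1+o(1))(1-\Phi(z))\asymp\varphi(z)/z .
\]
If moreover $\nu+z\sigma$ is an integer, then $\Prob[Z=\nu+z\sigma]=(1+o(1))\varphi(z)/\sigma$.
\end{lemma}

\end{document}
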